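# Vector bundles and the complemented subspace problem for separable Banach lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a norm-one projection on a *separable* Banach lattice whose range is not isomorphic to any Banach lattice, over both scalar fields. More generally, we attach to each vector bundle V a 1-complemented subspace Z(V) of a separable Banach lattice. Its isomorphism class determines V, and we decide exactly when it is isomorphic to a lattice. A second construction gives a (1+ρ)-complemented subspace of a uniformly convex space with a 1-unconditional basis that is isomorphic neither to a Banach lattice nor to its own complex conjugate.

## 1. Introduction

### Previous results

De Hevia, Martínez-Cervantes, Salguero-Alarcón and Tradacete [HMST], building on [PS], found a 1-complemented subspace of a C(K)-space that is not isomorphic to a Banach lattice. They also gave a complex example. Acuaviva [A] split a C(K)-space into two summands, neither of which is isomorphic to a lattice. All these spaces are nonseparable, and the survey [HT] lists the separable problem as open.

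We also recall a 2026 announcement by Acuaviva of projections of norm less than 1+ρ on superreflexive spaces with unconditional bases, whose ranges have no unconditional basis. In the real case the ranges fail DPR local unconditional structure, and so are not isomorphic to lattices. We have not been able to consult that work and describe it from memory. We treat these conclusions as known, but do not use them.

The last remark of [HMST] asks whether every complemented subspace of a complex Banach lattice is at least the complexification of a real Banach space. It notes that the known spaces not isomorphic to their conjugates, due to Bourgain, Kalton, Anisca and Ferenczi, cannot be complemented in lattices.

### New results

Call a projection Π *bicontractive* if ‖Π‖ ≤ 1 and ‖I−Π‖ ≤ 1.

**Theorem 1.** *Each of the following occurs for the range Z of a bicontractive projection on a separable Banach lattice. In each case Z\* is isometric to a Banach lattice.*

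1. *(Real scalars.) Z is not isomorphic to a Banach lattice, although it is isometric to the kernel of the projection, so that Z⊕Z is isomorphic to a lattice. The complexification of Z is isomorphic to a complex Banach lattice.*
2. *(Complex scalars.) Z is not isomorphic to its complex conjugate, hence not to any complexification or complex Banach lattice. As a real space it is not isomorphic to a Banach lattice.*
3. *(Either field, any given m ≥ 2.) The power $Z^j$ is isomorphic to a Banach lattice if and only if m divides j.*

This follows from a classification theorem. Call a vector bundle a *permutation bundle* if its base is covered by open sets carrying continuous frames that agree, as unordered sets, on overlaps. These frames form a covering space of the base. So a permutation bundle is trivial if it has rank one, or if the base is a simply connected finite complex. All bundle maps below cover the identity.

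**Theorem 2.** *Let M be a connected compact metric space with more than one point, and let 𝔽 be ℝ or ℂ. To each nonzero 𝔽-vector bundle V over M one can assign a Banach space Z(V) over 𝔽 with the following properties.*

**(a)** *Z(V) is the range of a bicontractive projection on a separable Banach lattice, and its dual is isometric to a Banach lattice. Moreover $Z(V\oplus W)\simeq Z(V)\oplus Z(W)$ and $Z(\overline V)\simeq\overline{Z(V)}$.*

**(b)** *Z(V) is isomorphic to a complemented subspace of Z(W) if and only if V is isomorphic to a subbundle of W. Also, Z(V) ≃ Z(W) if and only if V ≃ W.*

**(c)** *Z(V) is isomorphic to a Banach lattice over 𝔽 if and only if V is a permutation bundle.*

A real Banach space has *DPR local unconditional structure* if, for some C, each finite-dimensional subspace lies in a finite-dimensional subspace with a C-unconditional basis. Every space isomorphic to a Banach lattice has this property [FJT].

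**Theorem 3.** *For every ρ > 0 there are a uniformly convex complex Banach space with a 1-unconditional basis and a projection P on it, with ‖P‖ < 1+ρ, whose range is not isomorphic to its complex conjugate. As a real space, the range fails DPR local unconditional structure.*

Theorem 1 makes the counterexample of [HMST] separable while keeping the projection norm exactly one. Beyond all the results described above, the new points are:

- norm exactly one in the separable case;
- the classification in Theorem 2, and the behaviour of powers and complexifications;
- the negative answer to the conjugation question, both for contractive projections and inside spaces with unconditional bases.

The last sentence of Theorem 3 recovers the conclusion credited above to Acuaviva.

Two further strengthenings are impossible. The lattice in Theorem 1(1) cannot be a C(K)-space, by Benyamini [B]. In Theorem 3 one cannot have ‖P‖ = 1, by Kalton and Wood [KW]. We make no claim about general complemented subspaces of C[0,1] or $L_p$.

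### Borrowed ideas

The first construction is inspired by the odd functions and almost disjoint families of [PS], and by the missing-modulus argument of [HMST]. Separating finite-dimensional blocks by different exponents is a classical device.

The second construction transfers to Banach spaces the principle that a Chern insulator has no localized Wannier basis. It uses the symbol of [QWZ], real-space Chern number formulas as in [BES], Connes's cyclic cocycles [C], and interpolation with Hilbert space as in [P].

We use Krivine's inequality [LT, Theorem 1.f.14]: every bounded operator T between real Banach lattices satisfies
$$\Big\|\Big(\sum|Tx_i|^2\Big)^{1/2}\Big\|\le K_G\|T\|\,\Big\|\Big(\sum|x_i|^2\Big)^{1/2}\Big\|.\tag{1}$$

## 2. The spaces Z(V)

Put $L=M^{\mathbb N}$, $K=L^{\mathbb N}$ and $K_b=L^{b-1}$. Write $t\in K$ as $(t_b)_{b\ge1}$, where $t_b=(t_{b,i})_{i\ge1}$, and put $t_{<b}=(t_1,\dots,t_{b-1})\in K_b$. Fix a metric on K. Choose open sets $U_b\subset K$ such that:

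- $U_b$ depends only on $t_{<b}$;
- $\operatorname{diam}U_b\to0$;
- every point lies in infinitely many $U_b$.

To obtain them, list the members of finite covers by basic open sets, with mesh tending to zero, inserting empty sets when necessary. We also regard $U_b$ as a subset of $K_b$.

Let $p_b=4-1/b$. With $D_b=\sum_{c<b}m_c$, choose recursively integers $m_b\ge h_b\ge2$ such that
$$(D_b+h_b^{1/p_{b+1}})\,h_b^{-1/p_b}\le\frac1b,\qquad h_b\,m_b^{1/p_b-1/2}\le\frac1b.\tag{2}$$
Let
$$E=\Big(\bigoplus_b\ell_{p_b}^{m_b}(\ell_2^N)\Big)_{\ell_4}.$$
A function $f\in C(K;E)$ has coordinates $f_{b,i}:K\to\mathbb F^N$ for $i\le m_b$. Define
$$X_N=\{f\in C(K;E):\ \text{each } f_{b,i}\text{ depends only on }(t_{<b},t_{b,i})\text{ and vanishes off }U_b\}.$$
This is a closed sublattice of C(K;E), hence a separable Banach lattice. We write $f_{b,i}(\tau,\theta)$ for $\tau\in K_b$ and $\theta\in M$.

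Let $R_b$ be the band projection onto the b-th block. A family of continuous coordinates of the prescribed form belongs to $X_N$ exactly when its tails tend to zero uniformly on K. Note also that the complex $X_N$, viewed as a real space, is the real $X_{2N}$.

Realize V as a subbundle of $M\times\mathbb F^N$. Let $P_V(\theta)$ be the orthogonal projection onto the fibre $V_\theta$. Define
$$(\Pi_Vf)_{b,i}(\tau,\theta)=P_V(\theta)f_{b,i}(\tau,\theta),\qquad Z(V)=\Pi_VX_N.$$

**Proof of Theorem 2(a).** Both $\Pi_V$ and $I-\Pi_V=\Pi_{V^\perp}$ are contractive. Any bundle map G:V→W acts coordinatewise from Z(V) to Z(W), with norm at most $\max_\theta\|G(\theta)\|$. So isomorphic bundles give isomorphic spaces, and direct sums are preserved. Coordinatewise conjugation maps Z(V) onto $Z(\overline V)$.

Let d be the rank of V, and choose a Borel family of isometries $G(\theta):\mathbb F^d\to V_\theta$. A functional $v\in Z(V)^*$ is given on each coordinate by a unique $V^*$-valued measure on $U_b\times M$. By integration, v extends to finite families h of bounded Borel sections.

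The Hahn–Banach and Riesz theorems, applied to functions on K with values in finitely many blocks of E, give $|v(h)|\le\|v\|\sup_t\|h(t)\|_E$. Thus $v\mapsto v\circ G$ is a contraction from $Z(V)^*$ to $X_d^*$. The same construction with $G^{-1}$ gives a contractive inverse. ∎

## 3. Localization

In this section the scalars are real and $X=X_N$.

**Lemma 4.** *Let $p=p_b$ and 1/p+1/p′=1. Suppose that $f_i\in X$ and $g_i\in X^*$, for $i\le m_b$, satisfy*
$$\Big\|\Big(\sum_{i\in I}|f_i|^2\Big)^{1/2}\Big\|\le C|I|^{1/p},\qquad\Big\|\Big(\sum_{i\in I}|g_i|^2\Big)^{1/2}\Big\|\le C|I|^{1/p'}\tag{3}$$
*for every set I of indices. Then $|g_i(f_i-R_bf_i)|\le2\sqrt N\,C^2/b$ for some i.*

*Proof.* Write $m=m_b$, $h=h_b$ and $q=p_{b+1}$. Put $x_i=|f_i-R_bf_i|$ and $u_i=|g_i|$. By (3) and Cauchy–Schwarz, $\|\sum_ix_i\|\le Cm^{1/2+1/p}$. Hence $\sum_{l,i}u_l(x_i)\le C^2m^{3/2+1/p}$. Averaging over sets of size h gives such a set I with
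$$\sum_{l,i\in I,\ l\ne i}u_l(x_i)\le C^2h^2m^{1/p-1/2}.$$
We also have
$$\Big\|\bigvee_{i\in I}x_i\Big\|\le C\sqrt N\,(D_b+h^{1/q}).$$
Indeed, all scalar coordinates are at most C, which handles the blocks before b. For the later blocks, use $\|\bigvee|\xi_i|\|_2\le\sqrt N\max\|\xi_i\|_2$ in $\mathbb R^N$, and then Minkowski's inequality. The latter applies because $q\le p_c\le4$ for c > b.

The elements $z_l=(x_l-\sum_{i\in I\setminus\{l\}}x_i)^+$, for $l\in I$, are pairwise disjoint. Thus $\sum z_l\le\bigvee_{i\in I}x_i$, and
$$\sum_{l\in I}u_l(x_l)-\sum_{l,i\in I,\ l\ne i}u_l(x_i)\le\sum_{l\in I}u_l(z_l)\le\Big\|\bigvee_{l\in I}u_l\Big\|\,\Big\|\bigvee_{i\in I}x_i\Big\|\le C^2\sqrt N\,h^{1/p'}(D_b+h^{1/q}).$$
Divide by h and use (2). ∎

For each b and $\tau\in U_b\subset K_b$, fix a continuous $\varphi:K_b\to[0,1]$ that equals 1 at τ and vanishes off $U_b$. For $i\le m_b$ and θ∈M, define contractions
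$$J_i:\mathbb R^N\to X,\qquad Q_{i,\theta}:X\to\mathbb R^N$$
as follows. The (b,i)-coordinate of $J_i\xi$ is φξ, and its other coordinates are zero. We set $Q_{i,\theta}f=f_{b,i}(\tau,\theta)$. Then $Q_{i,\theta}J_i$ is the identity.

Let $\xi_1,\dots,\xi_N$ be the standard basis of $\mathbb R^N$. Let $\delta_{i,\theta,l}\in X_+^*$ be the l-th component of $Q_{i,\theta}$.

**Proposition 5.** *Let Y be a real Banach lattice, let S:X→Y and T:Y→X be bounded operators, and let ε > 0. There are b, $\tau\in U_b$ and $i\le m_b$ such that, with*
$$e_i=\sum_l|SJ_i\xi_l|,\qquad w_{i,\theta}=\sum_l|T^*\delta_{i,\theta,l}|,$$
*we have*
$$w_{i,\theta}\big(|S(I-J_iQ_{i,\theta})Ty|\big)\le\varepsilon\qquad\text{for all }\theta\in M\text{ and }|y|\le e_i.\tag{4}$$

*Proof.* Suppose not. Below, C depends only on N, ‖S‖ and ‖T‖.

*Step 1: one block.* Fix b and $\tau\in U_b$. Recall that $w(|z|)=\sup_{|v|\le w}|v(z)|$ for positive w. So for every $i\le m_b$ there are $\theta_i$, $|y_i|\le e_i$ and $|v_i|\le w_{i,\theta_i}$ such that
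$$f_i=(I-J_iQ_{i,\theta_i})Ty_i,\qquad g_i=S^*v_i$$
satisfy $|g_i(f_i)|>\varepsilon$. Note that $Q_{i,\theta_i}f_i=0$.

For each l and each set I of indices,
$$\Big\|\Big(\sum_{i\in I}|J_i\xi_l|^2\Big)^{1/2}\Big\|=|I|^{1/p_b},\qquad\Big\|\sum_{i\in I}\delta_{i,\theta_i,l}\Big\|\le|I|^{1/p_b'}.$$
The second estimate holds because all these functionals evaluate coordinates at a single point of K: take $t_{<b}=\tau$ and $t_{b,i}=\theta_i$.

Two applications of (1) give
$$\Big\|\Big(\sum_{i\in I}|g_i|^2\Big)^{1/2}\Big\|\le K_G^2\|S\|\|T\|\sum_l\Big\|\sum_{i\in I}\delta_{i,\theta_i,l}\Big\|.\tag{5}$$
In the same way, the square function of $(Ty_i)_{i\in I}$ has norm at most $NK_G^2\|S\|\|T\||I|^{1/p_b}$. The vectors $J_iQ_{i,\theta_i}Ty_i$ are uniformly bounded and lie in distinct coordinates of block b. So (3) holds.

By Lemma 4 there is $b_0$, independent of τ, such that for $b\ge b_0$ some index i satisfies $|g_i(R_bf_i)|>\varepsilon/2$.

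*Step 2: choosing a point of K.* We define $t_1,t_2,\dots$ recursively. If $b<b_0$ or $t_{<b}\notin U_b$, choose $t_b$ arbitrarily. Otherwise apply Step 1 with $\tau=t_{<b}$. For the resulting index i, put
$$g^b=g_i,\qquad f^b=R_bf_i,\qquad t_{b,i}=\theta_i.$$

On each coordinate (b,n), the functional $g^b$ is an $\mathbb R^N$-valued finite measure $\nu_n$ on $U_b\times M$. Since M is uncountable, for each $n\le m_b$ with $n\ne i$ we can choose $t_{b,n}$ so that $(\tau,t_{b,n})$ is not an atom of $\nu_n$. Choose the remaining entries of $t_b$ arbitrarily.

For every $n\le m_b$, the point $(\tau,t_{b,n})$ now contributes nothing to $\int f^b_{b,n}\,d\nu_n$. For n = i, this is because the integrand vanishes there. Multiply each coordinate of $f^b$ by a continuous [0,1]-valued function that vanishes near this point and equals 1 outside a small neighbourhood of it. By dominated convergence we obtain $z_b\in R_bX$ with
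$$\|z_b\|\le C,\qquad|g^b(z_b)|>\varepsilon/2.$$
Whatever the later choices, $z_b$ vanishes near the final point t.

*Step 3: the contradiction.* The set $B=\{b\ge b_0:t\in U_b\}$ is infinite. For b∈B, the function $z_b$ vanishes near t and off $U_b$. Since $\operatorname{diam}U_b\to0$, we may pass to an infinite subset of B on which the $z_b$ have disjoint supports in K. Then $\|\sum_{b\in I}|z_b|\|\le C$ for all finite I⊂B.

The evaluation functionals used to define the $g^b$ evaluate coordinates in distinct blocks, all at the same point t. As E is an $\ell_4$-sum, for each l their sum over b∈I has norm at most $|I|^{3/4}$. The argument for (5) therefore gives $\|\bigvee_{b\in I}|g^b|\|\le C|I|^{3/4}$. Hence
$$\frac\varepsilon2|I|\le\sum_{b\in I}|g^b|(|z_b|)\le\Big(\bigvee_{b\in I}|g^b|\Big)\Big(\sum_{b\in I}|z_b|\Big)\le C^2|I|^{3/4}.$$
This fails for large I. ∎

From now on J and $Q_\theta$ denote the maps supplied by Proposition 5. For complex scalars we apply the proposition to the real space $X_{2N}$. The resulting J and $Q_\theta$ are complex-linear.

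## 4. Proofs of Theorems 1 and 2

### Proof of Theorem 2(b)

Subbundles are direct summands, so the "if" parts follow from Section 2.

Conversely, realize V and W in the same $\mathbb F^N$ and put $X=X_N$. Suppose that Z(V) is isomorphic to a complemented subspace of Z(W). Then there are operators A and B on X with $AX\subset Z(W)$ and $BA=\Pi_V$.

Apply Proposition 5 with
$$Y=X\oplus X,\qquad Sx=(Ax,Bx),\qquad T(x_1,x_2)=x_1+x_2.$$
Taking $y=(AJ\xi_l,0)$ in (4) gives $\|Q_\theta B(I-JQ_\theta)AJ\xi_l\|\le\varepsilon$ for all l and θ. Since $Q_\theta\Pi_VJ=P_V(\theta)$, for small ε we get
$$\|P_V(\theta)-(Q_\theta BJ)(Q_\theta AJ)\|<1\qquad(\theta\in M).$$
So $Q_\theta AJ:V_\theta\to W_\theta$ is injective. It is continuous in θ, and therefore embeds V as a subbundle of W.

If Z(V) ≃ Z(W), there are embeddings in both directions. The ranks then agree, and the embeddings are isomorphisms. ∎

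### Proof of Theorem 2(c)

Suppose first that V is a permutation bundle. Give each fibre the coordinatewise lattice structure of its distinguished frame, and the Euclidean norm making that frame orthonormal. These norms are uniformly equivalent to the original ones, and the fibrewise lattice operations are continuous. Using them in every coordinate makes Z(V) a Banach lattice under an equivalent norm.

For the converse we need a stability lemma. Fix N, d and C ≥ 1. For real scalars, read Re y = y and Im y = 0.

An *ε-system* consists of a Banach lattice Y over 𝔽 with real part $Y_0$, positive elements $e\in Y_0$ and $w\in Y_0^*$, and 𝔽-linear maps $j:\mathbb F^N\to Y$ and $q:Y\to\mathbb F^N$. Writing $\|y\|_w=w(|\mathrm{Re}\,y|+|\mathrm{Im}\,y|)$, we require that:

- qj is an orthogonal projection of rank d;
- $|\mathrm{Re}\,j\xi|\le\|\xi\|e$, $\ \|qy\|\le\|y\|_w$ and $2w(e)\le C$;
- $\|y-jqy\|_w\le\varepsilon$ whenever $y\in Y_0$ and $|y|\le e$.

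The system defines a C-Lipschitz map $\mu(\xi)=q|\mathrm{Re}\,j\xi|$ on $\mathbb F^N$. We compare such maps in the supremum norm on the unit ball.

Let 𝓑 be the compact set of tuples $\beta=(a_1,\dots,a_d;c_1,\dots,c_d)$, where the $a_l\in\mathbb F^N$ are unit vectors, the $c_l$ are linear functionals of norm at most C, and $c_l(a_k)=\delta_{lk}$. Put
$$A_\beta=\{a_1,\dots,a_d\},\qquad\mu_\beta(\xi)=\sum_l|\mathrm{Re}\,c_l(\xi)|\,a_l.$$

**Lemma 6.** *For every η > 0 there is ε > 0 such that each ε-system admits β∈𝓑 with $\|\mu-\mu_\beta\|<\eta$ and $\|qja-a\|<\eta$ for all $a\in A_\beta$.*

*Proof.* Otherwise take a sequence of counterexamples with $\varepsilon_n\to0$, and a free ultrafilter 𝒰. Consider the vector lattice of sequences of real elements $(y_n)$ such that $|y_n|\le\lambda e_n$ for some constant λ. Divide it by the null ideal of the lattice seminorm $\lim_{\mathcal U}w_n(|y_n|)$. The result is a normed vector lattice $G_0$. Let G be $G_0$ or its complexification, according to the field.

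The systems induce linear maps $j:\mathbb F^N\to G$ and $q:G\to\mathbb F^N$. Here $jq=I_G$, and $qj=\lim_{\mathcal U}q_nj_n$ has rank d. So $G_0$ is a d-dimensional Archimedean vector lattice. It therefore has a basis of disjoint positive vectors $g_1,\dots,g_d$.

Normalize these so that each $a_l=qg_l$ is a unit vector, and write $j\xi=\sum c_l(\xi)g_l$. Then $c_l(a_k)=\delta_{lk}$. Since $\|g_l\|_w\ge1$, we have $|c_l(\xi)|\le\|j\xi\|_w\le C\|\xi\|$. This defines β∈𝓑.

Along 𝒰 we have $q_nj_na_l\to a_l$ and $\mu_n(\xi)\to q|\mathrm{Re}\,j\xi|=\mu_\beta(\xi)$. The latter convergence is uniform on the ball, by the Lipschitz bound. This is a contradiction. ∎

Now let T be an isomorphism from a Banach lattice Y onto Z(V), and put $S=T^{-1}\Pi_V$. Apply Proposition 5, and set $j=SJ$ and $q_\theta=Q_\theta T$. Then
$$q_\theta j=P_V(\theta),\qquad S(I-JQ_\theta)T=I-jq_\theta.$$
In the real case, (4) shows that $(Y,e_i,w_{i,\theta},j,q_\theta)$ is an ε-system for every θ. The constant $C=4N^2\|S\|\|T\|$ does not depend on ε.

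In the complex case, regard Y as the real lattice $Y_0\times Y_0$. Since j and $q_\theta$ are complex-linear, the elements $e_i$ and $w_{i,\theta}$ have the forms (e,e) and $(w_\theta,w_\theta)$. So we again get ε-systems with the same C.

In both cases $\mu_\theta(\xi)=(T|\mathrm{Re}\,j\xi|)_{b,i}(\tau,\theta)$ is jointly continuous in (θ,ξ).

The range of $\mu_\beta$ is the cone generated by $A_\beta$, so $\mu_\beta$ determines $A_\beta$. Put δ = 1/(4dC). By compactness there is η∈(0,δ) such that $\|\mu_\beta-\mu_\gamma\|<2\eta$ implies the existence of a bijection $\pi_{\gamma\beta}:A_\beta\to A_\gamma$ moving each point by less than δ. Choose ε for this η by Lemma 6. Then the open sets
$$O_\beta=\{\theta:\ \|\mu_\theta-\mu_\beta\|<\eta,\ \ \|P_V(\theta)a-a\|<\eta\text{ for all }a\in A_\beta\}$$
cover M. Distinct points of $A_\beta$ are at distance at least 1/C > 3δ. Hence the bijections $\pi_{\gamma\beta}$ are unique, and they compose consistently on triple overlaps.

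Take a finite subcover and a subordinate partition of unity $(\chi_\gamma)$. For $\theta\in O_\beta$ and $a\in A_\beta$, put
$$s_a(\theta)=\sum_\gamma\chi_\gamma(\theta)\,P_V(\theta)\,\pi_{\gamma\beta}(a)\in V_\theta.$$
Then $\|s_a(\theta)-a\|<2\delta$. So the matrix $(c_l(s_{a_k}(\theta)))$ is entrywise within 1/(2d) of the identity, and is invertible. Thus the $s_a$ form a continuous frame on $O_\beta$. By consistency of the bijections, these frames agree as sets on overlaps. So V is a permutation bundle. ∎

### Proof of Theorem 1

(1) Let V be the tautological (Möbius) line bundle over $\mathbb{RP}^1$, inside $\mathbb R^2$. It is nontrivial, so Z(V) is not isomorphic to a lattice. Rotation by π/2 maps V onto $V^\perp$, and so maps Z(V) isometrically onto $\ker\Pi_V$. The complexification of Z(V) is Z(V⊗ℂ), and complex bundles over a circle are trivial.

(2) Let V be the tautological line bundle over $\mathbb{CP}^1$. Then $c_1(\overline V)=-c_1(V)\ne c_1(V)$, so Theorem 2(b) applies. The underlying real bundle has nonzero Euler class and a simply connected base. Hence it is not a permutation bundle, and Theorem 2(c) applies.

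(3) Let $M=S^3\cup_me^4$, with attaching map of degree m. This space is simply connected. The cofibration sequence gives $\widetilde{KO}(M)\cong\widetilde K(M)\cong\mathbb Z/m$. Let V have rank at least 5 and represent a generator. Over a 4-complex, stably trivial bundles of such rank are trivial [H]. So $V^{\oplus j}$ is trivial exactly when m divides j. Apply Theorem 2(c). ∎

## 5. Proof of Theorem 3

This section is independent of Sections 2–4 and has its own notation.

### 5.1 The symbol

Let $\nu=(\nu_1,\nu_2,\nu_3):\mathbb T^2\to S^2$ be the normalization of the nowhere vanishing map
$$(\sin\omega_1,\ \sin\omega_2,\ 1-\cos\omega_1-\cos\omega_2).$$
The south pole has a single preimage, which is a regular point. So ν has degree ±1. Define the rank-one orthogonal projections
$$p_0=\frac12\begin{pmatrix}1+\nu_3&\nu_1-i\nu_2\\ \nu_1+i\nu_2&1-\nu_3\end{pmatrix},\qquad\mathbf p(\omega)=p_0(\omega_1,\omega_2)\otimes p_0(\omega_3,\omega_4).$$
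The form $\Omega_0=\operatorname{tr}(p_0\,dp_0\,dp_0)$ is i/2 times the pullback of the area form. Hence $\int\Omega_0=\pm2\pi i$. Moreover,
$$\operatorname{tr}(\mathbf p(d\mathbf p)^2)=\Omega:=\Omega_0(\omega_1,\omega_2)+\Omega_0(\omega_3,\omega_4),\qquad\operatorname{tr}(\mathbf p(d\mathbf p)^4)=\Omega\wedge\Omega.\tag{6}$$
The second identity holds because $\mathbf p$ has rank one and commutes with $(d\mathbf p)^2$.

Write $\mathbf p(\omega)=\sum_{v\in\mathbb Z^4}\mathbf p_ve^{iv\cdot\omega}$. Since $\mathbf p$ is real-analytic, there is η > 0 with
$$C_0=\sum_v\|\mathbf p_v\|_1e^{\eta\|v\|_\infty}<\infty,$$
where $\|\cdot\|_1$ is the sum of the moduli of the entries. Fix θ∈(0,1) with $C_0^\theta<1+\rho$. For s ≥ 1, define $\tilde s$ by $1/\tilde s=(1-\theta)/2+\theta/s$.

### 5.2 The space and the projection

Fix $1<u_1<s_1<u_2<s_2<\dots<3/2$. Let $\Lambda_n=(\mathbb Z/n)^4$, with the quotient d of the $\ell_\infty$ metric. We regard these sets as disjoint.

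Fix n and write $u=u_n$, $s=s_n$. We choose integers $h_c$ for $c\in\Lambda_n$, and afterwards an integer $m=m_n\ge\max h_c$. For $a\in\Lambda_n$, let $Y_a^0$ be $\mathbb C^m$ with the 1-symmetric norm
$$\|x\|_{Y_a^0}=\max\Big\{\|x\|_s,\ \max_{c\in\Lambda_n}e^{\eta d(a,c)}h_c^{1/s-1/u}\max_{|I|\le h_c}\|1_Ix\|_u\Big\}.$$
This norm is u-convex with constant one, and
$$\|x\|_{Y^0_a}\le e^{\eta d(a,a')}\|x\|_{Y^0_{a'}}.\tag{7}$$

Let $\mathbf 1_h$ be the indicator of h coordinates. On $\mathbf 1_h$, the term indexed by c equals
$$e^{\eta d(a,c)}h^{1/s}\min\{(h/h_c)^{1/u-1/s},\ (h_c/h)^{1/s}\}.$$
Choose the numbers $h_c$ so large and so lacunary that, for all $a,c\in\Lambda_n$,
$$\|\mathbf 1_1\|_{Y_a^0}=1,\qquad\|\mathbf 1_{h_c}\|_{Y_a^0}=e^{\eta d(a,c)}h_c^{1/s}.$$

Let $Y_a=[\ell_2^m,Y_a^0]_\theta$ be the complex interpolation space. Its basis is normalized and 1-symmetric, and $\|x\|_{\tilde s}\le\|x\|_{Y_a}$. In a 1-symmetric space, the norm and the dual norm of $\mathbf 1_h$ have product h. Interpolating both shows that $\|\mathbf 1_h\|_{Y_a}=h^{(1-\theta)/2}\|\mathbf 1_h\|_{Y_a^0}^\theta$. In particular,
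$$\|\mathbf 1_{h_a}\|_{Y_a}=e^{-\theta\eta d(a,a')}\|\mathbf 1_{h_a}\|_{Y_{a'}}.\tag{8}$$

Put
$$X=\Big(\bigoplus_n\bigoplus_{a\in\Lambda_n}\ell_2^4(Y_a)\Big)_{\ell_2}=[\ell_2,X^0]_\theta,$$
where $X^0$ is the same sum formed with the spaces $Y_a^0$. The space X has a 1-unconditional basis. It is uniformly convex because one endpoint is [CR].

Define
$$(Px)_a=\sum_{v\in\mathbb Z^4}\mathbf p_v\,x_{a+v}\qquad(a\in\Lambda_n),$$
where the matrices act on the $\ell_2^4$ index. This is an orthogonal projection on $\ell_2$. By (7), it has norm at most $C_0$ on $X^0$. Hence $\|P\|_X\le C_0^\theta<1+\rho$. Put Z = PX.

Let $R_a$ be the projection onto the summand indexed by a, and let $R^{(n)}=\sum_{a\in\Lambda_n}R_a$. The projection $R^{(n)}$ commutes with P.

### 5.3 Two trace estimates

Below, either operators are real-linear and tr is the real trace, or they are complex-linear and tr is the complex trace.

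**Lemma 7.** *The integers $m_n$ can be chosen so that the following hold for $a,a'\in\Lambda_n$, with constants C, γ > 0 independent of n.*

**(i)** *For all bounded operators A, B on X,*
$$|\operatorname{tr}(R_aBR_{a'}A)|\le Cm_ne^{-\gamma d(a,a')}\|A\|\|B\|.$$

**(ii)** *If H is any subspace of $(I-R^{(n)})X$, and $A:R_aX\to H$ and $B:H\to R_aX$ are bounded, then*
$$|\operatorname{tr}(BA)|\le Cm_ne^{-n}\|A\|\|B\|.$$

*Proof.* For complex-linear maps $\operatorname{tr}_{\mathbb R}=2\,\mathrm{Re}\operatorname{tr}_{\mathbb C}$. After multiplying by a unimodular scalar, it therefore suffices to treat real traces. The space $R_aX$ is a sum of eight 1-complemented copies of the real part of $Y_a$. So we may replace it by that real part, still denoted $Y_a$.

(i) Let $A:Y_a\to Y_{a'}$ and $B:Y_{a'}\to Y_a$ be contractions. Put
$$r=\widetilde{3/2}<2,\qquad\delta=e^{-\theta\eta d(a,a')}.$$
Every column of A or B has $\ell_r$-norm at most one. In $\operatorname{tr}(BA)=\sum A_{ij}B_{ji}$, the pairs with $\min(|A_{ij}|,|B_{ji}|)\le\delta$ therefore contribute at most
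$$\delta^{1-r/2}\sum|A_{ij}B_{ji}|^{r/2}\le m\delta^{1-r/2}.$$

The other pairs form a bipartite graph with degrees at most $\delta^{-r}$. This graph has no matching of size $h_a$. Indeed, averaging over signs shows that keeping only the matched entries of A gives a contraction. Applying it to the indicator of the matched columns would give $\delta\|\mathbf 1_{h_a}\|_{Y_{a'}}<\|\mathbf 1_{h_a}\|_{Y_a}$, contrary to (8).

So the graph has at most $2h_a\delta^{-r}$ edges, each contributing at most one. For large $m_n$ we obtain $|\operatorname{tr}(BA)|\le2m_n\delta^{1-r/2}$ for all a, a′.

(ii) Convexity and concavity exponents of lattices interpolate [P]. Thus the sum of the blocks of X with index greater than n is $\tilde u_{n+1}$-convex and 2/(1−θ)-concave, with constants one. It therefore has Rademacher type $\tilde u_{n+1}$, with a constant depending only on θ [LT, §1.f].

The earlier blocks are finite-dimensional. So $(I-R^{(n)})X$ has this type with a constant $T_n$ depending only on θ and $m_1,\dots,m_{n-1}$. For a random sign vector $\epsilon\in\{\pm1\}^m$,
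$$|\operatorname{tr}(BA)|=|\mathbb E\langle BA\epsilon,\epsilon\rangle|\le T_n\|A\|\|B\|\,m^{1/\tilde u_{n+1}}\,m^{1-1/\tilde s_n}.$$
Since $\tilde u_{n+1}>\tilde s_n$, it suffices to choose the $m_n$ large, one after another. ∎

### 5.4 Approximate cyclic cocycles

Let k∈{2,4}, and let $\pi:\mathbb Z^4\to\mathbb Z^k$ keep the first k coordinates. A tuple in $\Lambda_n$ of diameter less than n/4 lifts isometrically to $\mathbb Z^4$, uniquely up to translation. For such a tuple, use the lift to define
$$\sigma(a_0,\dots,a_k)=\det\big(\pi(a_1-a_0),\dots,\pi(a_k-a_0)\big).$$
For all other tuples put σ = 0. The function σ is alternating and bounded by $k!\,n^k$. For tuples of diameter less than n/4,
$$\sum_{j=0}^{k+1}(-1)^j\sigma(a_0,\dots,\widehat{a_j},\dots,a_{k+1})=0,\tag{9}$$
because the left side is a determinant with two rows of ones.

Define
$$\phi_n^k(A_0,\dots,A_k)=\frac1{n^4m_n}\sum_{a_0,\dots,a_k\in\Lambda_n}\sigma(a_0,\dots,a_k)\operatorname{tr}(R_{a_0}A_0R_{a_1}A_1\cdots R_{a_k}A_k).$$
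As k is even, this form is *cyclic*, that is, invariant under cyclic permutations of its arguments. The Hochschild boundary is
$$\partial(A_0\otimes\dots\otimes A_{k+1})=\sum_{j=0}^k(-1)^jA_0\otimes\dots\otimes A_jA_{j+1}\otimes\dots\otimes A_{k+1}\ -\ A_{k+1}A_0\otimes A_1\otimes\dots\otimes A_k.$$

**Lemma 8.** *As n→∞, the multilinear norm $\|\phi_n^k\partial\|$ tends to zero. With the complex trace,*
$$\phi_n^2(P,P,P)\to\pm\frac i{2\pi},\qquad\phi_n^4(P,\dots,P)\to-\frac1{2\pi^2}.$$

*Proof.* In each product of two adjacent operators in the formula for ∂, insert $I=\sum_{a\in\Lambda_n}R_a+(I-R^{(n)})$.

Lemma 7(ii) controls the terms containing $I-R^{(n)}$. In the remaining terms, the coefficient of $\operatorname{tr}(R_{a_0}A_0\cdots R_{a_{k+1}}A_{k+1})$ is minus the sum in (9), divided by $n^4m_n$. It vanishes unless two of the $a_j$ are at distance at least n/4, and then Lemma 7(i) applies. The number of terms and the size of σ are polynomial in n. Hence
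$$\|\phi_n^k\partial\|\le C'n^{24}(e^{-n}+e^{-\gamma n/4})\to0.$$

Next, by translation invariance,
$$\phi_n^k(P,\dots,P)=\sum_{v_0+\dots+v_k\equiv0\ (\mathrm{mod}\ n)}\sigma(0,v_0,v_0+v_1,\dots,v_0+\dots+v_{k-1})\operatorname{tr}(\mathbf p_{v_0}\cdots\mathbf p_{v_k}).$$
Here $|\sigma|\le k!(\sum\|v_j\|_\infty)^k$. By dominated convergence the limit is
$$\sum_{v_0+\dots+v_k=0}\det(\pi v_0,\dots,\pi v_{k-1})\operatorname{tr}(\mathbf p_{v_0}\cdots\mathbf p_{v_k})=\frac{i^{-k}}{(2\pi)^4}\int_{\mathbb T^4}\operatorname{tr}(\mathbf p(d\mathbf p)^k)\wedge\bigwedge_{j>k}d\omega_j.$$
Now use (6). ∎

### 5.5 Z is not isomorphic to its conjugate

Let Q be the entrywise conjugate of P. Its range is isometric to $\overline Z$. An isomorphism $Z\simeq\overline Z$ would give complex-linear operators A = QAP and B = PBQ with BA = P and AB = Q.

For $\phi=\phi_n^2$, direct expansion and cyclicity give
$$\begin{aligned}\phi\partial(B,A,P,P)&=\phi(P,P,P)-\phi(B,A,P),\\ \phi\partial(A,B,Q,Q)&=\phi(Q,Q,Q)-\phi(A,B,Q),\\ \phi\partial(B,A,B,A)&=2\phi(B,A,P)-2\phi(A,B,Q).\end{aligned}$$
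By Lemma 8, it follows that $\phi_n^2(P,P,P)-\phi_n^2(Q,Q,Q)\to0$. But these two numbers are complex conjugates, and the first tends to ±i/(2π). This is a contradiction.

### 5.6 Z fails DPR local unconditional structure

We use the following consequence of Connes's pairing of cyclic cohomology with $K_0$ [C, Chapter III, §3]. If ψ is a cyclic 5-linear form on an algebra and ψ∂ = 0, then $e\mapsto\psi(e,\dots,e)$ is additive on orthogonal idempotents. The real case follows by complexification. We need a uniform approximate version.

**Lemma 9.** *There is an absolute constant $C_1$ with the following property. If $e_1,\dots,e_L$ are the minimal idempotents of the real algebra $\ell_\infty^L$, then every cyclic 5-linear form ψ on this algebra satisfies*
$$\Big|\psi(1,\dots,1)-\sum_l\psi(e_l,\dots,e_l)\Big|\le C_1\|\psi\partial\|.$$

*Proof.* For a partition α of {0,…,k}, let $T_L(\alpha)$ be the sum of all tensors $e_{l_0}\otimes\dots\otimes e_{l_k}$ whose indices have exactly the equality pattern α. Extend $T_L$ linearly to formal combinations of partitions.

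Multiplying two cyclically adjacent factors sends $T_L(\alpha)$ to zero if their positions lie in different classes. Otherwise it sends $T_L(\alpha)$ to $T_L(\alpha')$, where α′ is obtained by merging the two positions. So ∂ and the cyclic shift λ act on formal combinations of partitions by rules independent of L.

Let z be the sum of all partitions of {0,…,4} with at least two classes. Then
$$T_Lz=1^{\otimes5}-\sum_le_l^{\otimes5}.$$
By Connes's theorem and finite-dimensional duality, $T_6z\in\operatorname{im}\partial+\operatorname{im}(1-\lambda)$. Average such a representation over the permutations of $e_1,\dots,e_6$. For k ≤ 5, the tensors $T_6(\alpha)$ form a basis of the invariant tensors. Hence
$$z=\partial x+(1-\lambda)y$$
for fixed formal combinations x and y. Consequently $\psi(T_Lz)=\psi\partial(T_Lx)$ for every L.

It remains to bound the projective tensor norm of each $T_L(\alpha)$ independently of L. By inclusion–exclusion, $T_L(\alpha)$ is a fixed combination of tensor products of diagonal tensors $\sum_le_l^{\otimes j}$, with the factors reordered. Each diagonal tensor has norm at most one, because
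$$\sum_le_l^{\otimes j}=\mathbb E\big[\epsilon^1\otimes\dots\otimes\epsilon^{j-1}\otimes(\epsilon^1\cdots\epsilon^{j-1})\big]$$
for independent random sign vectors $\epsilon^1,\dots,\epsilon^{j-1}$. ∎

Suppose that the real space Z has DPR local unconditional structure, with constant $C_2$. For each n choose a finite-dimensional real space F, with $R^{(n)}Z\subset F\subset Z$, that has a $C_2$-unconditional basis. Then $H=(I-R^{(n)})F$ is contained in F.

For an operator D on F, let $\widehat D=DPR^{(n)}$, an operator on X. Using the real trace, define
$$\psi_n(D_0,\dots,D_4)=\phi_n^4(\widehat D_0,\dots,\widehat D_4).$$
The difference
$$\widehat{DD'}-\widehat D\,\widehat{D'}=D(I-R^{(n)})D'PR^{(n)}$$
factors through H, with product of norms at most ‖P‖‖D‖‖D′‖. By Lemma 7(ii), these differences contribute to $\|\psi_n\partial\|$ at most a polynomial in n times $e^{-n}$. Together with Lemma 8, this gives $\|\psi_n\partial\|\to0$.

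If D has rank one, then $\widehat D=x^*(\cdot)\,x$ for some x and $x^*$. In that case
$$\operatorname{tr}(R_{a_0}\widehat D\cdots R_{a_4}\widehat D)=\prod_jx^*(R_{a_j}x)$$
is symmetric in the $a_j$. Since σ is alternating, $\psi_n(D,\dots,D)=0$.

The diagonal operators of the basis of F give a unital homomorphism from $\ell_\infty^{\dim F}$ into the operators on F. It has norm at most $C_2$ and sends minimal idempotents to rank-one operators. By Lemma 9,
$$|\phi_n^4(P,\dots,P)|=|\psi_n(I,\dots,I)|\le C_1C_2^6\|\psi_n\partial\|\to0.$$
But we are using the real trace, so by Lemma 8 the left side tends to $1/\pi^2$. This contradiction completes the proof of Theorem 3. ∎
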